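\documentclass[11pt, twoside]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\oRe}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\Gin}{\Gamma_{\mathrm{in}}}
\newcommand{\Gout}{\Gamma_{\mathrm{out}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
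\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\title{Slow Mixing of the Two-Periodic Aztec Diamond and the Fortress}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Glauber dynamics on uniformly weighted domino tilings mixes in polynomial time. On the fortress, a domain of the square-octagon lattice, the same dynamics has been observed to be slow, but exponential lower bounds have required additional weights. We prove that the mixing time on the unweighted fortress of order $n$ is at least $e^{cn}$. The same bound holds for the two-periodic Aztec diamond at every non-uniform value of its parameter, and for a class of weights that are not periodic in one direction. It persists if the dynamics may resample blocks of linear size. We compute the correlation kernel on the central column by adapting the pole counting argument that Shea (2025) used for the split two-periodic Aztec diamond. From this kernel we show that an averaged height is quantized, up to an exponentially unlikely event, although its variance stays bounded away from zero.
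\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Local Dynamics and Dimer Models}
A \textit{dimer model} on a finite graph with positive edge weights selects a perfect matching with probability proportional to the product of the weights of its edges. On a planar bipartite graph there is a natural Markov chain with this stationary measure. One picks a bounded face uniformly at random. If every second edge of the face is in the matching, one chooses between the two ways of matching the face with probabilities proportional to their weights. This chain is the \textit{Glauber dynamics}. For uniform domino and lozenge tilings it mixes in polynomial time, by the work of Luby, Randall and Sinclair \cite{LRS01} and of Randall and Tetali \cite{RT00}. Sharper bounds were obtained by Wilson \cite{Wil04} and by Laslier and Toninelli \cite{LT15}, among others.

These models have only frozen and rough phases. Periodic dimer models can also have a \textit{smooth} (or gaseous) phase \cite{KOS06}, in which correlations decay exponentially and the height function forms a facet. The standard examples are the \textit{two-periodic Aztec diamond} \cite{CY14,CJ16} and the \textit{fortress} \cite{Pro03}, a domain of the square-octagon lattice on which a smooth region appears under the uniform measure. The Glauber dynamics has been used to sample fortresses, and it appears to converge slowly. Bhakta and Randall \cite{BR17} took up the problem of explaining this, and proved exponential lower bounds for weighted versions of the chain in certain ranges of the weights. To our knowledge the problem has remained open for the uniform measure on the fortress, and for two-periodic weights close to uniform.

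The equilibrium theory is much more developed. Duits and Kuijlaars \cite{DK21} and Berggren and Duits \cite{BD19} found double contour integral formulas for the two-periodic model, and these were extended to other periodic weights in \cite{Ber21,BB23}. Berggren and Nicoletti \cite{BN25} showed that the height of a smooth facet remains random in the limit, with a discrete Gaussian law. This suggests a mechanism for slow mixing: the facet has several likely heights, and it can move between them only by letting a long level line pass through it. A similar mechanism slows down the low temperature solid-on-solid model above a wall \cite{CLMST14}. The difficulty here is to bound the probability of the intermediate states at an exponential scale when there is no small parameter for a contour expansion.

Our starting point is the work of Shea \cite{She25} on the \textit{split two-periodic Aztec diamond} (see also \cite{She26}), in which two different weightings meet along a vertical interface. The product of transfer matrices is cut at the interface. By counting orders of poles at the single point where these matrices are singular, Shea replaces an intractable spectral projection by a rank one matrix that combines the dominant directions of the two halves. We observe that this count needs no periodicity on either side. On the interface it identifies the correlation kernel with multiplication by a $2\times2$ projection modulo a power of $z-1$. That description is exact, and it yields both estimates needed for a bottleneck.

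The results are stated in Section \ref{section:results}. We derive the kernel in Section \ref{section:kernel} and use it in Section \ref{section:height} to study an averaged height. The mixing time bounds are proved in Section \ref{section:bottleneck}. Two lemmas on the projection are deferred to Section \ref{section:projection}.

\subsection{The Layered Two-Periodic Aztec Diamond} \label{section:model}
The Aztec diamond of size $n$ has black vertices $(2j,2k+1)$, with $0\le j\le n$ and $0\le k\le n-1$, and white vertices $(2j+1,2k)$, with $0\le j\le n-1$ and $0\le k\le n$. Two vertices are adjacent if they differ by $(\pm1,\pm1)$. For $0\le j,k\le n-1$, the face centered at $(2j+1,2k+1)$ is called the \textit{cell} $(j,k)$. Every edge lies on exactly one cell.

Given positive numbers $s_0,\dots,s_{n-1}$, we give all four edges of the cell $(j,k)$ the weight
\begin{equation} \label{eq:weights}
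\omega_{j,k}=\begin{cases} s_j & \text{if } k \text{ is even},\\ 1 & \text{if } k \text{ is odd}.\end{cases}
\end{equation}
We write $\PP$ for the resulting measure on perfect matchings. Multiplying all edges at one vertex by a constant does not change $\PP$. In particular we may rescale all cells in one column, or multiply all the $s_j$ by a common factor. We use the second freedom to assume that $s_{\lfloor n/2\rfloor}=1$.

\begin{definition} \label{def:alternating}
Let $0<\kappa<1/2$. The weights are $\kappa$-\emph{alternating} if the signs of $s_{j+1}-s_j$ alternate and
\[
\gamma_j:=\min\{s_j/s_{j+1},\,s_{j+1}/s_j\}\in[\kappa,1-\kappa]\qquad\text{for } 0\le j\le n-2 .
\]
We call column $j$ \emph{low} if $s_j$ is smaller than its neighbors, and \emph{high} otherwise.
\end{definition}

The two-periodic Aztec diamond with parameter $a>0$ has weight $a$ on the cells with $j+k$ even and weight $1$ on the others. It corresponds to a sequence proportional to $(a,a^{-1},a,a^{-1},\dots)$, which is alternating whenever $a\ne1$. The split model of \cite{She25}, with $0<\alpha,\beta<1$, corresponds to $(\alpha^2,1,\alpha^2,1,\dots,\beta^2,1,\beta^2,1)$ and is also alternating.

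To construct the \textit{fortress} of order $n$, color the cells as a checkerboard and choose one color. In each cell of that color, delete the four edges, draw a small square inside, and join its corners to the four vertices of the cell by four \textit{legs}. The result is a domain of the square-octagon lattice, with some pendant edges on its boundary. For $\lambda>0$ we give the legs weight $1$ and all other edges weight $\lambda$. The uniform measure is the case $\lambda=1$.

\subsection{A Related Particle Process and the Dynamics} \label{section:particles}
Throughout we write
\[
N=\lceil n/2\rceil,\qquad J=\lfloor n/2\rfloor .
\]
The vertical line $x=n$ is the \textit{interface}. It contains $2N$ vertices, which are black if $n$ is even and white if $n$ is odd. We number them $k=0,\dots,2N-1$ from the bottom and call them sites. A site carries a \textit{particle} if it is matched to the left (for even $n$) or to the right (for odd $n$). For $0\le y\le N-1$, let $\nu_y\in\{0,1,2\}$ be the number of particles on the sites $2y$ and $2y+1$. The fortress contains the same interface vertices, and the same definitions apply to it.

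Let $Q$ be a transition matrix on perfect matchings with stationary measure $\PP$. Its mixing time is
\[
\tmix=\min\Big\{t:\ \max_M\|Q^t(M,\cdot)-\PP\|_{\mathrm{TV}}\le \tfrac14\Big\}.
\]

\begin{definition}
The chain $Q$ is $\eps$-\emph{local} if, whenever $Q(M,M')>0$, any two sites $k,k'$ at which the particle configurations of $M$ and $M'$ differ satisfy $|k-k'|\le\eps n$.
\end{definition}

The Glauber dynamics is $\eps$-local for every fixed $\eps>0$ once $n$ is large. An $\eps$-local chain may also resample an entire horizontal strip of height $\eps n$, or everything on one side of the interface, in a single step. It need not be reversible.

\section{Summary of Results} \label{section:results}
We first state the bounds on the mixing time. We then give the correlation kernel, relate it to the kernel of the split model, and describe the two properties of the height that produce the bottleneck. Unless another dependence is indicated, $c$ and $C$ denote positive constants that depend only on $\kappa$ and may change from line to line.

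\subsection{A Lower Bound on the Mixing Time}

\begin{theorem} \label{theorem:main}
For every $\kappa\in(0,1/2)$ there are $\eps,c>0$ and $n_0$ such that the following holds for all $n\ge n_0$ and all $\kappa$-alternating weights. There is a set $A$ of matchings with $cn^{-2}\le\PP(A)\le 1/2$ such that, for every $\eps$-local chain $Q$ with stationary measure $\PP$,
\begin{equation} \label{eq:bottleneck}
\frac{1}{\PP(A)}\sum_{M\in A,\ M'\notin A}\PP(M)Q(M,M')\le \tfrac14 e^{-cn}.
\end{equation}
Consequently $\tmix\ge e^{cn}$. If $Q$ is reversible, its spectral gap is at most $e^{-cn}$.
\end{theorem}

\begin{corollary} \label{cor:main}
In each of the following models there is a constant $c>0$, depending on the parameters, such that the Glauber dynamics satisfies $\tmix\ge e^{cn}$ for all large $n$.
\begin{enumerate}
\item The two-periodic Aztec diamond with any $a\neq1$.
\item The split two-periodic Aztec diamond with any $\alpha,\beta\in(0,1)$.
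\item The fortress with any $\lambda\ne1/\sqrt2$, and in particular the unweighted fortress.
\end{enumerate}
\end{corollary}

Together with \cite{LRS01,RT00}, this shows that the Glauber dynamics on the two-periodic Aztec diamond mixes in polynomial time if and only if $a=1$, that is, exactly when the model has no smooth region.

\begin{remark}
We do not prove a matching upper bound, and we make no attempt to optimize $c$. General doubly periodic weights are not of the form \eqref{eq:weights} and are not covered here.
\end{remark}

\subsection{The Correlation Kernel on the Interface} \label{section:kernelstatement}
We identify a finitely supported sequence $(f(k))_{k\ge0}$ with the vector polynomial
\[
f(z)=\Big(\sum_y f(2y)z^y,\ \sum_y f(2y+1)z^y\Big)^{T}.
\]
Functions on the interface then form the space $\mathcal P_N$ of vector polynomials of degree less than $N$. If $F$ is a $2\times2$ matrix function analytic at $1$, we define an operator on $\mathcal P_N$ by
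\[
\mathsf M_Ff=Ff \bmod (z-1)^N .
\]
In other words, $\mathsf M_Ff$ is the Taylor polynomial of $Ff$ at $1$ of degree less than $N$. Note that $\mathsf M_F\mathsf M_G=\mathsf M_{FG}$. Next we introduce the matrices
\[
X=\begin{pmatrix}0&z\\1&0\end{pmatrix},\qquad D_j=\begin{pmatrix}s_j&0\\0&1\end{pmatrix},\qquad \Phi_j^{\pm}=D_j^{-1}(1\pm X)^2D_j .
\]
Since $X^2=z$, they satisfy
\begin{equation} \label{eq:central}
(1+X)(1-X)=1-z,\qquad \Phi_j^+\Phi_j^-=\Phi_j^-\Phi_j^+=(1-z)^2 .
\end{equation}
Let $e$ and $\check e$ each be one of the two standard basis vectors. For alternating weights we take $e=(0,1)^T$ if column $n-1$ is low and $e=(1,0)^T$ if it is high, and we choose $\check e$ from column $0$ by the same rule. Put
\[
u_j=\Phi_j^+\Phi_{j+1}^+\cdots\Phi_{n-1}^+e,\qquad \check u_j=\Phi_{j-1}^-\Phi_{j-2}^-\cdots\Phi_0^-\check e ,
\]
and
\[
(U,\check U)=\begin{cases}(u_J,\ \check u_J)& \text{if } n \text{ is even},\\[2pt] \big((1+X)D_Ju_{J+1},\ (1-X)D_J\check u_J\big)&\text{if } n\text{ is odd}.\end{cases}
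\]
The entries of $U(1)$ are positive and those of $\check U(1)$ have opposite signs, so these two vectors are independent. Let $\Pi(z)$ be the projection onto $U(z)$ along $\check U(z)$. It is a rational function of $z$ and is analytic at $1$.

\begin{theorem} \label{theorem:kernel}
For all positive $s_0,\dots,s_{n-1}$, the particles form a determinantal point process with correlation kernel $\KK=\mathsf M_\Pi$. For $0\le y,y'\le N-1$, the $2\times2$ block of $\KK$ with rows $2y,2y+1$ and columns $2y',2y'+1$ is
\begin{equation} \label{eq:kernel}
\KK(y,y')=\frac1{2\pi\im}\oint_{\Gamma_1}\Pi(w)\,w^{y'-y-1}\frac{E_y(w)}{(w-1)^N}\,\dd w,\qquad E_y(w)=\sum_{i=y+1}^N\binom Ni(-1)^{N-i}w^i,
\end{equation}
where $\Gamma_1$ is a small positively oriented circle around $1$.
\end{theorem}

Since $\KK$ is a projection of rank $N$, there are always exactly $N$ particles.

\subsection{Comparison to the Split Two-Periodic Aztec Diamond}
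When both points lie on the interface, the kernel of \cite{She25} depends on the weights only through the matrix $2F_{\beta,1}F_{\alpha,1}/(1+2g_{\alpha,\beta})$. Here $F_{\alpha,1}$ and $F_{\beta,1}$ are the dominant spectral projections of the two periodic transfer matrices, and $\frac12+g_{\alpha,\beta}$ is the trace of their product. This matrix is a rank one projection whose range comes from one half of the diamond and whose kernel comes from the other. The matrix $\Pi$ plays the same role, with the eigenvectors replaced by the products $U$ and $\check U$. The form of Theorem \ref{theorem:kernel}, and the idea of proving it by counting poles at $1$, are therefore taken from \cite{She25}, which builds on \cite{BD19}. We give a direct proof from the Kasteleyn matrix because we need arbitrary $s_j$ and both parities of $n$.

\subsection{Behavior of the Averaged Height}
For the rest of this section the weights are $\kappa$-alternating. Let $\eps\in(0,1/8)$ be a small constant, depending only on $\kappa$, that is fixed in Section \ref{section:prelim}. Set
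\[
\ell=\lfloor\eps N\rfloor,\qquad y_0=\lfloor N/2\rfloor,\qquad I=\{y\in\Z:|y-y_0|\le2\ell\}.
\]

\begin{definition}
A \emph{ramp} is a nondecreasing function $W:\Z\to[0,1]$ such that $W(y)=0$ for $y\le y_0-2\ell$, $W(y)=1$ for $y\ge y_0+2\ell$, and $W(y+1)-W(y)\le1/\ell$ for all $y$. The associated \emph{averaged height} is
\[
H_W=\sum_{y=0}^{N-1}W(y)(\nu_y-1).
\]
\end{definition}

Up to normalization, $\sum_{y'\ge y}(\nu_{y'}-1)$ is the usual height function on the interface, and $H_W$ is its average with weights $W(y)-W(y-1)$. The possible values of $H_W$ are finely spaced. Nevertheless it is almost confined to a shifted copy of the integers.

\begin{proposition} \label{prop:quantized}
There is a real number $\mu$, depending on $n$ and the weights, with the following property. For every $\delta\in(0,1/4]$ there are $c_\delta,C_\delta>0$, depending only on $\delta$ and $\kappa$, such that every ramp $W$ satisfies
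\[
\PP\big(\dist(H_W-\mu,\Z)\ge\delta\big)\le C_\delta e^{-c_\delta N}.
\]
\end{proposition}

\begin{proposition} \label{prop:variance}
There is $c_1>0$, depending only on $\kappa$, such that $\Var H_W\ge c_1$ for all large $n$ and every ramp $W$.
\end{proposition}

The first proposition says that the facet sits at a well defined level, and the second says that this level is random. For periodic weights, Proposition \ref{prop:variance} is in line with the limit theorem of \cite{BN25}, which we do not use.

\begin{remark}
The observable $e^{2\pi\im H_W}$ is the twist operator of Lieb, Schultz and Mattis \cite{LSM61}. Its expectation was used by Resta \cite{Res98} to define the polarization of an insulator, and $\mu$ is the corresponding Berry phase. To reach an exponential estimate we will control the powers of this observable up to an order proportional to $N$.
\end{remark}

\section{Derivation of the Correlation Kernel} \label{section:kernel}
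This section proves Theorem \ref{theorem:kernel}. We first describe the kernel in terms of functions annihilated by the Kasteleyn matrix on one half of the diamond. We then construct such functions, separately for even and odd $n$.

\subsection{An Intermediate Correlation Kernel}
Let $K$ be the weighted adjacency matrix, with white rows and black columns, in which each edge from a white vertex to its northwest neighbor carries a minus sign. Every bounded face has four sides and exactly one minus sign, so $K$ is a Kasteleyn matrix \cite{Kas61}. By Kenyon's formula \cite{Ken97}, distinct edges $\mathtt w_1\mathtt b_1,\dots,\mathtt w_m\mathtt b_m$ all belong to the matching with probability
\begin{equation} \label{eq:kenyon}
\prod_{i=1}^mK(\mathtt w_i,\mathtt b_i)\,\det\big[K^{-1}(\mathtt b_i,\mathtt w_j)\big]_{i,j=1}^m .
\end{equation}
Write $K=K_L+K_R$, where $K_L$ contains the edges to the left of the interface and $K_R$ those to the right.

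Let $g$ be a function on the interface, extended by zero. For even $n$, we say that $g$ \textit{extends to the right} if it is the restriction of a function $f$ on black vertices that is supported in $x\ge n$ and satisfies $K_Rf=0$. For odd $n$, we say so if $g=Kf$ for a function $f$ on black vertices that is supported in $x>n$. Extension to the left is defined symmetrically.

\begin{lemma} \label{lem:intermediate}
The particles form a determinantal point process with a kernel $\KK$ such that $\KK g=g$ if $g$ extends to the right, and $\KK g=0$ if $g$ extends to the left.
\end{lemma}

\begin{proof}
Sum \eqref{eq:kenyon} over the possible partners of $m$ given sites. By multilinearity the process is determinantal, and $\KK$ is the restriction to the interface of $K^{-1}K_L$ for even $n$, and of $K_RK^{-1}$ for odd $n$.

Let $n$ be even. If $f$ extends $g$ to the right, then $K_Lg=K_Lf=Kf$. Hence $K^{-1}K_Lg=f$, which restricts to $g$. If $f$ extends $g$ to the left, then $K_Lg=K_L(g-f)=K(g-f)$. Hence $K^{-1}K_Lg=g-f$, which vanishes on the interface.

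Let $n$ be odd and $g=Kf$. Then $K_RK^{-1}g=K_Rf$. This equals $g$ if $f$ is supported in $x>n$, and equals $0$ if $f$ is supported in $x<n$.
\end{proof}

For a function $f$ on black vertices put $f_j(k)=f(2j,2k+1)$, with $f_j(k)=0$ outside $0\le k\le n-1$. The value of $Kf$ at $(2j+1,2k)$ is
\[
\omega_{j,k}\big(f_{j+1}(k)-f_j(k)\big)+\omega_{j,k-1}\big(f_{j+1}(k-1)+f_j(k-1)\big).
\]
The matrix $X$ shifts a sequence up by one. So the restriction of $Kf$ to the line $x=2j+1$ is the vector polynomial
\begin{equation} \label{eq:Kf}
(1+X)D_jf_{j+1}-(1-X)D_jf_j .
\end{equation}
By \eqref{eq:central}, this vanishes exactly when $f_{j+1}=T_jf_j$, where
\[
T_j=\frac{\Phi_j^-}{1-z},\qquad T_j^{-1}=\frac{\Phi_j^+}{1-z}.
\]
Both matrices have a simple pole at $1$ and no other finite pole. On the vectors of Section \ref{section:kernelstatement}, however, they produce a zero rather than a pole:
\begin{equation} \label{eq:gain}
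T_ju_j=(1-z)u_{j+1},\qquad T_j^{-1}\check u_{j+1}=(1-z)\check u_j .
\end{equation}
We also note that $D_j$ preserves the largest index in the support of a sequence, while $1\pm X$ raises it by exactly one. Thus, if $f_j$ and $f_{j+1}$ are polynomials for which \eqref{eq:Kf} vanishes, their supports have the same largest index.

Take any $g\in\mathcal P_N$. We have $g=\mathsf M_\Pi g+\mathsf M_{1-\Pi}g$. The first term is congruent to $U\varphi$ and the second to $\check U\check\varphi$ modulo $(z-1)^N$, where $\varphi$ and $\check\varphi$ are scalar functions analytic at $1$. By Lemma \ref{lem:intermediate}, the identity $\KK=\mathsf M_\Pi$ follows if we show that
\begin{equation} \label{eq:claim}
\begin{aligned}
g\in\mathcal P_N,\quad g=U\varphi+O\big((z-1)^N\big)\quad&\Longrightarrow\quad g\text{ extends to the right},\\
g\in\mathcal P_N,\quad g=\check U\varphi+O\big((z-1)^N\big)\quad&\Longrightarrow\quad g\text{ extends to the left}.
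\end{aligned}
\end{equation}
Formula \eqref{eq:kernel} then follows as well. Indeed, the Taylor polynomial of degree less than $N$ of a function $\phi$ analytic at $1$ is
\[
\frac1{2\pi\im}\oint_{\Gamma_1}\frac{\phi(w)}{(w-1)^N}\,\frac{(w-1)^N-(z-1)^N}{w-z}\,\dd w,
\]
and the coefficient of $z^y$ in the last fraction is $w^{-y-1}E_y(w)$.

\subsection{Proof of Theorem \ref{theorem:kernel} when $n$ is even}
Here $J=N$ and $n=2N$. Suppose that $g=u_N\varphi+O((z-1)^N)$. Define $f_N=g$ and $f_{j+1}=T_jf_j$ for $N\le j<n$. Each step lowers the order of the error by at most one, so \eqref{eq:gain} gives
\[
f_j=(1-z)^{j-N}u_j\varphi+O\big((z-1)^{2N-j}\big),\qquad N\le j\le 2N .
\]
Thus $f_j$ has no pole at $1$. It is rational and has no other finite pole, so it is a polynomial. Its support lies in $0\le k\le n-1$ because that of $g$ does. Hence $f$ extends $g$ to the right. The second line of \eqref{eq:claim} follows in the same way by applying the $N$ matrices $T_{N-1}^{-1},\dots,T_0^{-1}$ in turn.

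\subsection{Proof of Theorem \ref{theorem:kernel} when $n$ is odd}
Here $J=N-1$ and $n=2N-1$. Suppose that $g=U\varphi+O((z-1)^N)$. The matrix $(1+X)^{-1}$ has a simple pole at $1$, so
\[
f_{J+1}:=D_J^{-1}(1+X)^{-1}g=u_{J+1}\varphi+O\big((z-1)^{N-1}\big).
\]
There remain $N-1$ steps $f_{j+1}=T_jf_j$ before we reach $j=n$. As above, all the $f_j$ are polynomials. The support of $g$ lies in $0\le k\le n$, so that of each $f_j$ lies in $0\le k\le n-1$. Setting $f_j=0$ for $j\le J$, we get $Kf=g$ from \eqref{eq:Kf}. For the second line of \eqref{eq:claim} we start from $f_J=-D_J^{-1}(1-X)^{-1}g$ and take $N-1$ steps to the left. This completes the proof. \qed

\section{Asymptotics of the Averaged Height} \label{section:height}
In this section we prove Propositions \ref{prop:quantized} and \ref{prop:variance}. The weights are $\kappa$-alternating and $n$ is large. We begin with the contours and the properties of $\Pi$ that both proofs need.

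\subsection{Preliminaries on the Contours} \label{section:prelim}
Let $\eta=\kappa^2/36$ and
\[
\Omega=\big\{z\in\mathbb C:\ |z-1|^2\le4(1+\eta)|z|\big\}.
\]
In polar coordinates the condition reads $|z|+|z|^{-1}\le4+4\eta+2\cos(\arg z)$. So $\Omega$ is a closed annular domain, bounded by a curve $\Gin$ inside the unit circle and a curve $\Gout$ outside it. We orient both counterclockwise. The domain lies in $\{1/7\le|z|\le7\}$ and contains the annulus $\{|z|+|z|^{-1}\le2+4\eta\}$. On both curves,
\begin{equation} \label{eq:contour}
\frac{2^N|w|^{N/2}}{|w-1|^N}=e^{-c_0N},\qquad c_0=\tfrac12\log(1+\eta).
\end{equation}
We also define
\[
\Delta(z)=\tr\big[(1-\Pi(1))\Pi(z)\big].
\]
The next two lemmas are proved in Section \ref{section:projection}. They are the only places where we use that the weights alternate.

\begin{lemma} \label{lem:analytic}
We can write $\Pi(z)=\mathbf u(z)\mathbf v(z)$, where $\mathbf u$ is a column vector, $\mathbf v$ is a row vector, and $\mathbf v\mathbf u=1$. Their entries are rational functions with real coefficients, bounded by $C$ on $\Omega$.
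\end{lemma}

\begin{lemma} \label{lem:positive}
We have
\[
\frac1{2\pi}\int_{-\pi}^{\pi}\frac{\oRe\Delta(e^{\im\theta})}{4\sin^2(\theta/2)}\,\dd\theta\ \ge\ \frac{\kappa^2}{54}.
\]
\end{lemma}

For a function $F$ analytic near the unit circle, let $\widehat F(k)$ be the coefficient of $z^k$ in its Laurent series there. Near the center of the diamond, the kernel is exponentially close to the translation invariant kernel with symbol $\Pi$. For the two-periodic model an estimate of this kind appears in \cite{CJ16,DK21}.

\begin{lemma} \label{lem:local}
For $y,y'\in I$ we have $\|\KK(y,y')-\widehat\Pi(y-y')\|\le C\,7^{2\ell}e^{-c_0N}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:analytic}, the integrand of \eqref{eq:kernel} has no singularity in $\Omega$ other than $w=1$. We may therefore replace $\Gamma_1$ by $\Gout-\Gin$. On $\Gin$ we have $|E_y(w)|\le2^N|w|^y$, and on $\Gout$ we have $|E_y(w)-(w-1)^N|\le2^N|w|^y$. The term $(w-1)^N$ on $\Gout$ contributes $\widehat\Pi(y-y')$. By \eqref{eq:contour}, the remaining integrands are bounded by $C|w|^{y'-N/2-1}e^{-c_0N}$.
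\end{proof}

The error terms below all have the form $C^\ell e^{-c_0N}$, with finitely many constants $C$ that do not depend on $\eps$. We fix $\eps$ so small that each of them is at most $e^{-c_0N/2}$.

\subsection{Proof of Proposition \ref{prop:quantized}}
We show that the Fourier coefficients of $H_W$ modulo $1$ are close to the values of an analytic function of small growth. A finite difference of high order then gives the tail bound.

\subsubsection{Step 1: Reduction to a translation invariant kernel}
Let $\theta\in2\pi\im\Z$. Then $g=e^{\theta W}-1$ vanishes outside $I$ and $|g|\le2$. Since the process is determinantal,
\[
\EE\,e^{\theta H_W}=e^{-\theta\sum_{y\in I}W(y)}\det(1+g\KK),
\]
where the determinant is over the $d=2|I|$ sites corresponding to $I$. Let $P$ be the operator on $\ell^2(\Z;\mathbb C^2)$ with blocks $\widehat\Pi(y-y')$. Its norm is at most $C$. For $d\times d$ matrices,
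\[
|\det B-\det B'|\le d\,\|B-B'\|\max\{\|B\|,\|B'\|\}^{d-1}.
\]
By Lemma \ref{lem:local}, replacing $\KK$ by $P$ therefore changes the determinant by at most $C^\ell e^{-c_0N}$.

Let $\mathsf U$ and $\mathsf V$ be the operators of convolution with $\widehat{\mathbf u}$ and $\widehat{\mathbf v}$. Then $P=\mathsf U\mathsf V$, and $\mathsf V\mathsf U$ is the identity on $\ell^2(\Z)$. Hence
\[
\det(1+gP)=\det(1+\mathsf Vg\mathsf U)=\det(\mathsf Ve^{\theta W}\mathsf U).
\]
The prefactor $e^{-\theta\sum_{y\in I}W(y)}$ is the determinant of $e^{-\theta W}$ on $\ell^2(\Z)$, which is a finite rank perturbation of the identity. We conclude that
\begin{equation} \label{eq:fourier}
\big|\EE\,e^{\theta H_W}-\det(1+T(\theta))\big|\le C^\ell e^{-c_0N}\qquad\text{for all }\theta\in2\pi\im\Z,
\end{equation}
where $T(\theta)$ is the operator on $\ell^2(\Z)$ with entries
\begin{equation} \label{eq:T}
T_{ij}(\theta)=\sum_{y\in\Z}\widehat{\mathbf v}(i-y)\,\widehat{\mathbf u}(y-j)\,\big(e^{\theta(W(y)-W(j))}-1\big).
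\end{equation}

\subsubsection{Step 2: Analytic continuation}
By Lemma \ref{lem:analytic} there is $b>0$, depending only on $\kappa$, such that $\|\widehat{\mathbf u}(k)\|$ and $\|\widehat{\mathbf v}(k)\|$ are at most $Ce^{-4b|k|}$. We now use \eqref{eq:T} to define $T(\theta)$ for all complex $\theta$ with $|\theta|\le b\ell$.

The difference $W(y)-W(j)$ is at most $|y-j|/\ell$ in absolute value, and it vanishes unless $|y-j|\ge\dist(j,I)$. Using $|e^x-1|\le|x|e^{|x|}$, we obtain
\[
|T_{ij}(\theta)|\le C\frac{|\theta|}{\ell}\sum_{|k|\ge\dist(j,I)}e^{-4b|i-j-k|}\,|k|\,e^{-3b|k|}\le C\frac{|\theta|}{\ell}\,e^{-b|i-j|-b\dist(j,I)} .
\]
The entries are absolutely summable, uniformly in $\theta$. So $T(\theta)$ is trace class and analytic in $\theta$, and its Hilbert--Schmidt norm satisfies $\|T(\theta)\|_2^2\le C|\theta|^2/\ell$.

For the trace we use $|e^x-1-x|\le|x|^2e^{|x|}$ and the identity $\sum_j(W(j+k)-W(j))=k$. They give
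\[
|\Tr T(\theta)-\theta\mu|\le C|\theta|^2/\ell,\qquad \mu:=\sum_{k\in\Z}k\,\widehat{\mathbf v}(-k)\,\widehat{\mathbf u}(k).
\]
The number $\mu$ is real and does not depend on $W$. Every trace class operator satisfies
\[
|\det(1+T)|\le\exp\big(\oRe\Tr T+\tfrac12\|T\|_2^2\big),
\]
see \cite[Chapter 9]{Sim05}. It follows that the function
\[
\chi(\zeta)=e^{-2\pi\im\zeta\mu}\det\big(1+T(2\pi\im\zeta)\big)
\]
is analytic for $|\zeta|<b\ell/2\pi$ and satisfies there
\begin{equation} \label{eq:growth}
|\chi(\zeta)|\le e^{C_2|\zeta|^2/\ell},
\end{equation}
with $C_2$ depending only on $\kappa$.

\subsubsection{Step 3: A finite difference}
Set
\[
R=\ell\min\Big\{\frac{b}{4\pi},\ \frac{\delta}{eC_2},\ 1\Big\},\qquad m=\Big\lfloor\frac{\delta R}{e}\Big\rfloor .
\]
Then $m\le R/2$, and \eqref{eq:growth} gives $|\chi|\le e^{\delta R/e}\le e^{m+1}$ on the circle $|\zeta|=R$. We use the expansion
\[
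\sin^{2m}(\pi x)=4^{-m}\sum_{k=-m}^m(-1)^k\binom{2m}{m+k}e^{2\pi\im kx},
\]
in which the absolute values of the coefficients sum to $1$. By the residue theorem,
\[
\sum_{k=-m}^m(-1)^{m-k}\binom{2m}{m+k}\chi(k)=\frac{(2m)!}{2\pi\im}\oint_{|\zeta|=R}\frac{\chi(\zeta)\,\dd\zeta}{\prod_{k=-m}^m(\zeta-k)} .
\]
The right side is at most $2(4m/R)^{2m}e^{m+1}$ in absolute value. Combining this with \eqref{eq:fourier},
\[
\EE\sin^{2m}\big(\pi(H_W-\mu)\big)\le2\Big(\frac{2m}R\Big)^{2m}e^{m+1}+C^\ell e^{-c_0N}.
\]
If $\dist(x,\Z)\ge\delta$ then $|\sin\pi x|\ge2\delta$. Our choice of $m$ gives $m/(\delta R)\le e^{-1}$ and $(2\delta)^{-2m}\le e^R\le e^\ell$. Markov's inequality now yields
\[
\PP\big(\dist(H_W-\mu,\Z)\ge\delta\big)\le2e^{1-m}+(eC)^\ell e^{-c_0N}\le2e^{1-m}+e^{-c_0N/2}.
\]
Since $m$ grows linearly in $N$, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:variance}}
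We compare $H_W$ with the statistic $S=\sum_yy\,\nu_y$, whose covariance with any linear statistic can be computed exactly. For $\phi$ analytic at $1$, let $\rho(\phi)$ be the coefficient of $(z-1)^N$ in its Taylor series. Let $b_y$ be the coefficient of $z^y$ in $(z-1)^{N-1}$.

\begin{lemma} \label{lem:covariance}
For any real function $V$ on $\{0,\dots,N-1\}$,
\[
\Cov\Big(\sum_yV(y)\nu_y,\ S\Big)=-N\rho(B_V\Delta),\qquad\text{where } B_V(z)=\sum_yV(y)b_yz^y .
\]
\end{lemma}

\begin{proof}
Multiplication by $y$ acts on $\mathcal P_N$ as $Y=z\,\dd/\dd z$. Since $\KK^2=\KK$, the covariance equals
\[
\Tr(VY\KK)-\Tr(V\KK Y\KK)=\Tr\big(V(1-\KK)[Y,\KK]\big).
\]
For $f\in\mathcal P_N$ write $\KK f=\Pi f-(z-1)^Nh$, where $h$ is analytic at $1$ and $h(1)=\rho(\Pi f)$. Applying $Y$ and reducing modulo $(z-1)^N$ gives
\[
[Y,\KK]f=\mathsf M_{z\Pi'}f-N(z-1)^{N-1}\rho(\Pi f).
\]
Therefore
\[
(1-\KK)[Y,\KK]f=\mathsf M_{z(1-\Pi)\Pi'}f-N(z-1)^{N-1}(1-\Pi(1))\,\rho(\Pi f).
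\]
We have $\tr\Pi=\tr\Pi^2=1$, so $\tr[(1-\Pi)\Pi']=0$. Hence each diagonal block of the first operator on the right has trace zero. The $y$-th diagonal block of the second has trace $-Nb_y\rho(z^y\Delta)$. Multiplying by $V(y)$ and summing proves the lemma.
\end{proof}

The same trace identities show that $\Delta(1)=\Delta'(1)=0$. First take $V(y)=y$, so that $B_V=(N-1)z(z-1)^{N-2}$. By Lemmas \ref{lem:covariance} and \ref{lem:analytic},
\begin{equation} \label{eq:varS}
\Var S=-\tfrac12N(N-1)\Delta''(1)\le CN^2 .
\end{equation}
Next take $V=W$ and write
\[
\rho(B_W\Delta)=\frac1{2\pi\im}\Big(\oint_{\Gout}-\oint_{\Gin}\Big)\frac{B_W(w)\Delta(w)}{(w-1)^{N+1}}\,\dd w .
\]
On $\Gin$ we have $|B_W(w)|\le2^N|w|^{y_0-2\ell}$. On $\Gout$ we have $|B_W(w)-(w-1)^{N-1}|\le2^N|w|^{y_0+2\ell}$. By \eqref{eq:contour}, up to an error of at most $C^\ell e^{-c_0N}$, the right side equals
\[
\frac1{2\pi\im}\oint_{\Gout}\frac{\Delta(w)}{(w-1)^2}\,\dd w=-\frac1{2\pi}\int_{-\pi}^\pi\frac{\Delta(e^{\im\theta})}{4\sin^2(\theta/2)}\,\dd\theta .
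\]
Here we moved the contour to the unit circle, using that the integrand is analytic at $1$. Lemma \ref{lem:positive} gives $\Cov(H_W,S)\ge\kappa^2N/60$ for large $n$. The proposition follows from \eqref{eq:varS} and the Cauchy--Schwarz inequality. \qed

\section{Construction of the Bottleneck} \label{section:bottleneck}
We now combine the two propositions. The level of the facet can be read from either of two separated parts of the interface, and an $\eps$-local move leaves one of the two readings unchanged.

\subsection{Proof of Theorem \ref{theorem:main}}
Let $W^-$ be the ramp that increases linearly from $0$ to $1$ on $[y_0-2\ell,y_0-\ell]$, and let $W^+$ be the ramp that does so on $[y_0+\ell,y_0+2\ell]$. The functions
\[
W_i=W^-+\frac{i}{2N}(W^+-W^-),\qquad 0\le i\le2N,
\]
are also ramps. Put $\delta=\min\{1/8,\sqrt{c_1}/4\}$, and let $\mathcal G$ be the event that $\dist(H_{W_i}-\mu,\Z)<\delta$ for every $i$. By Proposition \ref{prop:quantized} and a union bound,
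\begin{equation} \label{eq:good}
\PP(\mathcal G^c)\le Ce^{-cN}.
\end{equation}
Let $Z$ be the integer nearest to $H_{W^-}-\mu$, with ties broken upward. We always have $|H_{W_{i+1}}-H_{W_i}|\le1/2<1-2\delta$. So on $\mathcal G$ all the numbers $H_{W_i}-\mu$ have the same nearest integer. In particular, on $\mathcal G$, $Z$ is also the integer nearest to $H_{W^+}-\mu$.

\subsubsection{The level is preserved by local moves}
Suppose that $M,M'\in\mathcal G$ and $Q(M,M')>0$. The set of $y$ at which $\nu_y$ differs between $M$ and $M'$ has diameter at most $\eps n/2+1\le2\ell$. It is therefore contained in $\{y\le y_0+\ell\}$ or in $\{y\ge y_0-\ell\}$. In the first case $W^+$ vanishes on this set, so $H_{W^+}$ is unchanged. In the second case $W^-=1$ on this set, and $H_{W^-}$ is unchanged because the number of particles is fixed. In both cases
\begin{equation} \label{eq:preserved}
Z(M)=Z(M').
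\end{equation}

\subsubsection{The level is random}
The difference $H_{W^-}-\mu-Z$ is at most $1/2$ in absolute value, and less than $\delta$ on $\mathcal G$. By \eqref{eq:good} its $L^2$ norm is at most $2\delta$ for large $n$. Proposition \ref{prop:variance} then gives $\Var Z\ge c_1/4$.

Since $|H_{W^-}|\le N$, the values of $Z$ lie in an interval of length $3N$. Let $z_0$ be an integer median of $Z$ in this interval. Then $\Var Z\le9N^2\,\PP(Z\ne z_0)$. Hence one of the events $\{Z<z_0\}$ and $\{Z>z_0\}$ has probability at least $c_1/(72N^2)$. We call that event $A$. Since $z_0$ is a median, $\PP(A)\le1/2$.

\subsubsection{Conclusion}
By \eqref{eq:preserved}, a transition from $A$ to $A^c$ must start or end in $\mathcal G^c$. As $\PP$ is stationary,
\[
\sum_{M\in A,\ M'\notin A}\PP(M)Q(M,M')\le2\,\PP(\mathcal G^c).
\]
With \eqref{eq:good} this proves \eqref{eq:bottleneck} for large $n$, after decreasing $c$.

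The rest is the standard bottleneck argument \cite[Chapter 7]{LP17}. Let $\Lambda$ be the left side of \eqref{eq:bottleneck}. Started from $\PP(\,\cdot\,|A)$, the chain leaves $A$ within $t$ steps with probability at most $t\Lambda$. Its distance from $\PP$ at time $t$ is thus at least $\frac12-t\Lambda$, so $\tmix\ge1/(4\Lambda)\ge e^{cn}$. For a reversible chain, the indicator of $A$ is a test function showing that the spectral gap is at most $2\Lambda$. \qed

\subsection{Proof of Corollary \ref{cor:main}}
Parts (1) and (2) follow from Theorem \ref{theorem:main} and the identifications in Section \ref{section:model}. For part (3) we use urban renewal, as in \cite{Pro03}.

Consider one modified cell of the fortress, and record which of its four outer vertices are matched along legs. The total weight inside the cell is $2\lambda^2$ if none are, $\lambda$ if two adjacent ones are, $1$ if all four are, and $0$ otherwise. For an ordinary cell with edge weight $\omega$, the corresponding weights are $1$, $\omega$, $2\omega^2$ and $0$. When $\omega=1/(2\lambda)$, the first list is $2\lambda^2$ times the second.

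Hence the assignment of each vertex of the Aztec diamond to the cell in which it is matched has the same law in the fortress as in the Aztec diamond with checkerboard cell weights $1/(2\lambda)$ and $\lambda$. These weights are alternating when $2\lambda^2\ne1$. The particles are determined by this assignment, so the two particle processes have the same law. The proof of Theorem \ref{theorem:main} used only this law, stationarity and $\eps$-locality. Rotating a square or an octagon is an $\eps$-local move for large $n$, so the proof applies to the fortress. \qed

\section{Analysis of the Projection} \label{section:projection}
It remains to prove Lemmas \ref{lem:analytic} and \ref{lem:positive}. Both rest on a scalar recursion for the directions of $u_j$ and $\check u_j$.

\subsection{A Recursion for the Directions}
Write $z=\zeta^2$ with $\oRe\zeta\ge0$, and put
\[
p=\tfrac12(\zeta+\zeta^{-1}),\qquad\text{so that}\qquad \oRe p\ge0,\qquad p^2-1=\frac{(z-1)^2}{4z}.
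\]
With $G=\diag(1,\zeta^{-1})$ we have
\[
(1\pm X)^2=2\zeta\,G\begin{pmatrix}p&\pm1\\\pm1&p\end{pmatrix}G^{-1}.
\]
It follows by induction that
\begin{equation} \label{eq:directions}
u_j\propto\big(1,\ s_jm_j/\zeta\big)^T,\qquad \check u_{j+1}\propto\big(1,\ -s_j\check m_j/\zeta\big)^T,
\end{equation}
where
\begin{equation} \label{eq:mrec}
m_j=\frac{1+px_j}{p+x_j},\quad x_j=\frac{s_{j+1}}{s_j}m_{j+1},\qquad\qquad \check m_j=\frac{1+p\check x_j}{p+\check x_j},\quad \check x_j=\frac{s_{j-1}}{s_j}\check m_{j-1}.
\end{equation}
By our choice of $e$ and $\check e$, the starting values $x_{n-1}$ and $\check x_0$ equal $0$ in a high column and $\infty$ in a low column. For odd $n$ the definitions of $U$ and $\check U$ give
\begin{equation} \label{eq:odd}
U\propto\big(1+\zeta x_J,\ 1+x_J/\zeta\big)^T,\qquad \check U\propto\big(1+\zeta\check x_J,\ -1-\check x_J/\zeta\big)^T .
\end{equation}

Now set $(r_j,\xi_j)=(1/m_j,\,x_j)$ if column $j$ is high, and $(r_j,\xi_j)=(m_j,\,1/x_j)$ if it is low. Because high and low columns alternate, \eqref{eq:mrec} takes the same form in both cases:
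\begin{equation} \label{eq:rrec}
r_j=\frac{p+\xi_j}{1+p\xi_j},\qquad \xi_j=\gamma_jr_{j+1},\qquad \xi_{n-1}=0 .
\end{equation}
We define $\check r_j$ and $\check\xi_j$ from $\check m_j$ and $\check x_j$ in the same way. They satisfy the same recursion, run from the left, with $\check\xi_j=\gamma_{j-1}\check r_{j-1}$ and $\check\xi_0=0$. All of these quantities are odd rational functions of $p$ with real coefficients.

\subsection{Proof of Lemma \ref{lem:analytic}}
Abbreviate $r=r_J$, $\xi=\xi_J$ and $\check\xi=\check\xi_J$, and recall that $s_J=1$. By \eqref{eq:directions} and \eqref{eq:odd}, the vectors $U$ and $\check U$ are proportional to the vectors $\mathbf u$ and $\check{\mathbf u}$ in the following table.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|c|c|c}
 & $\mathbf u^T$ & $\check{\mathbf u}^T$ & $\det(\mathbf u,\check{\mathbf u})$\\ \hline
$n$ even, $J$ low & $(1,\ r/\zeta)$ & $(-\zeta\check\xi,\ 1)$ & $1+r\check\xi$\\ \hline
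$n$ even, $J$ high & $(\zeta r,\ 1)$ & $(1,\ -\check\xi/\zeta)$ & $-(1+r\check\xi)$\\ \hline
$n$ odd, $J$ low & $(z+\zeta\xi,\ 1+\zeta\xi)$ & $(z+\zeta\check\xi,\ -1-\zeta\check\xi)$ & $-2z(1+p\xi)(1+r\check\xi)$\\ \hline
$n$ odd, $J$ high & $(1+\zeta\xi,\ 1+\xi/\zeta)$ & $(1+\zeta\check\xi,\ -1-\check\xi/\zeta)$ & $-2(1+p\xi)(1+r\check\xi)$
\end{tabular}
\end{center}
Every entry is even in $\zeta$, and is therefore a rational function of $z$ with real coefficients. Define the row vector $\mathbf v$ by $\mathbf vf=\det(f,\check{\mathbf u})/\det(\mathbf u,\check{\mathbf u})$. Then $\Pi=\mathbf u\mathbf v$ and $\mathbf v\mathbf u=1$. It suffices to show that on $\Omega$
\begin{equation} \label{eq:needed}
|r|,\ |\xi|,\ |\check\xi|\le C,\qquad |1+p\xi|\ge c,\qquad|1+r\check\xi|\ge c .
\end{equation}
On $\Omega$ we have $|p^2-1|\le1+\eta$, and so $|p|\le2$ and $\oRe p^2\ge-\eta$. We distinguish two cases.

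\subsubsection{Case 1: $|p|\le\kappa/3$}
If $|\xi_j|\le(1-\kappa)/2$, then
\[
|r_j|\le\frac{\kappa/3+(1-\kappa)/2}{1-\kappa/6}\le\frac12,
\]
and hence $|\xi_{j-1}|\le(1-\kappa)/2$. By induction all $r_j$ and $\xi_j$ have modulus at most $1/2$. The same holds for $\check r_j$ and $\check\xi_j$, and \eqref{eq:needed} follows.

\subsubsection{Case 2: $|p|>\kappa/3$}
Here $2(\oRe p)^2=|p|^2+\oRe p^2\ge\kappa^2/9-\eta$, so $\oRe p\ge\kappa/6$. Suppose that $\oRe\xi_j\ge0$. Then
\[
|1+p\xi_j|\ge|p|\oRe(1/p)\ge\kappa/12 .
\]
Moreover,
\[
\oRe\big[(p+\xi_j)\overline{(1+p\xi_j)}\big]=(1+|\xi_j|^2)\oRe p+(1+|p|^2)\oRe\xi_j\ge(1+|\xi_j|^2)\oRe p,
\]
while $|p+\xi_j|^2$ and $|1+p\xi_j|^2$ are both at most $(1+|p|^2)(1+|\xi_j|^2)$. Therefore
\[
\oRe r_j\ge\kappa/30,\qquad\oRe(1/r_j)\ge\kappa/30 .
\]
In particular $|r_j|\le30/\kappa$ and $\oRe\xi_{j-1}\ge0$. By induction these bounds hold for all $j$, and likewise for $\check r_j$ and $\check\xi_j$. Finally,
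\[
|1+r\check\xi|=|r|\,|1/r+\check\xi|\ge(\kappa/30)^2 .
\]
This proves \eqref{eq:needed}. \qed

\subsection{Proof of Lemma \ref{lem:positive}}
Writing the two projections in terms of their ranges and kernels gives the cross-ratio
\begin{equation} \label{eq:cross}
\Delta(z)=\frac{\det\big(U(1),U(z)\big)\,\det\big(\check U(1),\check U(z)\big)}{\det\big(U(1),\check U(1)\big)\,\det\big(U(z),\check U(z)\big)},
\end{equation}
in which each of the four vectors may be rescaled. Let $z=e^{\im\theta}$ with $|\theta|<\pi$. Then $\zeta=e^{\im\theta/2}$, $p=\cos(\theta/2)\in(0,1]$ and $1-p^2=\sin^2(\theta/2)$. The map $x\mapsto(1+px)/(p+x)$ sends $[0,\infty]$ into $[p,1/p]$. So all $m_j$ and $\check m_j$ lie in $[p,1/p]$, and they equal $1$ at $z=1$.

\subsubsection{Case 1: $n$ is even}
Write $m=m_J$, $\check m=\check m_{J-1}$ and $s=s_{J-1}\in[\kappa,1/\kappa]$. Substituting \eqref{eq:directions} into \eqref{eq:cross},
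\[
\Delta=\frac{s\,(m+\check m-m\check m\zeta^{-1}-\zeta)}{(1+s)(m+s\check m)} .
\]
The real part of the expression in parentheses in the numerator is
\[
m+\check m-p(1+m\check m)=(m-p)(1-p\check m)+(1-p^2)\check m\ge(1-p^2)\check m .
\]
By symmetry it is also at least $(1-p^2)m$. Since $m+s\check m\le(1+s)\max\{m,\check m\}$, we get
\[
\oRe\Delta\ge\frac{s}{(1+s)^2}\sin^2(\theta/2)\ge\frac\kappa4\sin^2(\theta/2).
\]
The integral in the lemma is thus at least $\kappa/16\ge\kappa^2/54$.

\subsubsection{Case 2: $n$ is odd}
Write $x=x_J$ and $\check x=\check x_J$, which are positive. Substituting \eqref{eq:odd} into \eqref{eq:cross},
\[
\Delta=\frac{x\check x\,\sin^2(\theta/2)}{1+x\check x+p(x+\check x)}\ge\frac{x}{1+x}\cdot\frac{\check x}{1+\check x}\,\sin^2(\theta/2)\ge0 .
\]
For $|\theta|\le2\pi/3$ we have $p\ge1/2$, so $x,\check x\ge\kappa/2$ and $\Delta\ge(\kappa/3)^2\sin^2(\theta/2)$. The integral is thus at least $\frac23\cdot\frac14\cdot\frac{\kappa^2}9=\frac{\kappa^2}{54}$. \qed

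\begin{thebibliography}{99}

\bibitem{Ber21} T.~Berggren. Domino tilings of the Aztec diamond with doubly periodic weightings. \emph{Ann. Probab.}, 49, 2021.

\bibitem{BB23} T.~Berggren and A.~Borodin. Geometry of the doubly periodic Aztec dimer model. arXiv:2306.07482, 2023.

\bibitem{BD19} T.~Berggren and M.~Duits. Correlation functions for determinantal processes defined by infinite block Toeplitz minors. \emph{Adv. Math.}, 356:106766, 2019.

\bibitem{BN25} T.~Berggren and M.~Nicoletti. Gaussian free field and discrete Gaussians in periodic dimer models. Preprint, 2025.

\bibitem{BR17} P.~Bhakta and D.~Randall. Sampling weighted perfect matchings on the square-octagon lattice. \emph{Theoret. Comput. Sci.}, 699, 2017.

\bibitem{CLMST14} P.~Caputo, E.~Lubetzky, F.~Martinelli, A.~Sly, and F.~L. Toninelli. Dynamics of $(2+1)$-dimensional SOS surfaces above a wall: slow mixing induced by entropic repulsion. \emph{Ann. Probab.}, 42, 2014.

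\bibitem{CJ16} S.~Chhita and K.~Johansson. Domino statistics of the two-periodic Aztec diamond. \emph{Adv. Math.}, 294:37--149, 2016.

\bibitem{CY14} S.~Chhita and B.~Young. Coupling functions for domino tilings of Aztec diamonds. \emph{Adv. Math.}, 259, 2014.

\bibitem{DK21} M.~Duits and A.~B.~J. Kuijlaars. The two-periodic Aztec diamond and matrix valued orthogonal polynomials. \emph{J. Eur. Math. Soc.}, 23, 2021.

\bibitem{Kas61} P.~W. Kasteleyn. The statistics of dimers on a lattice: I. \emph{Physica}, 27, 1961.

\bibitem{Ken97} R.~Kenyon. Local statistics of lattice dimers. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 33, 1997.

\bibitem{KOS06} R.~Kenyon, A.~Okounkov, and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.}, 163, 2006.

\bibitem{LT15} B.~Laslier and F.~L. Toninelli. How quickly can we sample a uniform domino tiling of the $2L\times2L$ square via Glauber dynamics? \emph{Probab. Theory Related Fields}, 161, 2015.

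\bibitem{LP17} D.~A. Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}. American Mathematical Society, second edition, 2017.

\bibitem{LSM61} E.~Lieb, T.~Schultz, and D.~Mattis. Two soluble models of an antiferromagnetic chain. \emph{Ann. Physics}, 16, 1961.

\bibitem{LRS01} M.~Luby, D.~Randall, and A.~Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.}, 31, 2001.

\bibitem{Pro03} J.~Propp. Generalized domino-shuffling. \emph{Theoret. Comput. Sci.}, 303, 2003.

\bibitem{RT00} D.~Randall and P.~Tetali. Analyzing Glauber dynamics by comparison of Markov chains. \emph{J. Math. Phys.}, 41, 2000.

\bibitem{Res98} R.~Resta. Quantum-mechanical position operator in extended systems. \emph{Phys. Rev. Lett.}, 80, 1998.

\bibitem{She25} M.~Shea. Split two-periodic Aztec diamond. arXiv:2502.18349, 2025.

\bibitem{She26} M.~Shea. The $t$-split two-periodic Aztec diamond model. arXiv:2606.19507, 2026.

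\bibitem{Sim05} B.~Simon. \emph{Trace Ideals and Their Applications}. American Mathematical Society, second edition, 2005.

\bibitem{Wil04} D.~B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.}, 14, 2004.

\end{thebibliography}

\end{document}
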